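\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title[Hyperbolic sigma models of higher rank]
{Spontaneous symmetry breaking of hyperbolic sigma models of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With $n$ replicas, the bosonic sector of a disordered electron system is modelled by a sigma model with target space $\mathrm{U}(n,n)/\mathrm{U}(n)\times\mathrm{U}(n)$. Spencer and Zirnbauer bounded its moments for $n=1$ in dimension $d\ge3$ and asked about higher rank. We prove that all moments stay bounded in the thermodynamic limit, for every $n$ and at every temperature. The probability that a spin strays a distance $u$ from the origin is at most $C\exp(-cu^3/\log^2u)$, and the power $3$ is optimal for $d=3$. The moment bounds extend to all transient graphs, and to an infinite series of targets in each of the ten symmetry classes.
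\end{abstract}
\maketitle

\section{Introduction}

Transport in a disordered solid is governed by averages of products of retarded and advanced Green's functions. Wegner \cite{W} found that the field theory of such averages has a non-compact symmetry. Extended states should correspond to a phase in which this symmetry is spontaneously broken, so that the fields remain bounded as the regularization is removed. Spencer and Zirnbauer \cite{SZ} established such a phase for the simplest model of this kind, whose target is the hyperbolic plane $\mathrm{H}^2$. The main problem they left open was the extension to targets of higher rank. We solve it here for their model with any number of replicas.

Let $\Lambda=(\mathbb{Z}/L\mathbb{Z})^d$ with $L\ge3$, and let $s=\diag(1_n,-1_n)$. The spin at $j\in\Lambda$ is a matrix $S_j=T_jsT_j^{-1}$ with $T_j\in\mathrm{U}(n,n)$, that is, $T_j^*sT_j=s$. It ranges over the symmetric space $\mathrm{U}(n,n)/K$ of rank $n$, where $K=\mathrm{U}(n)\times\mathrm{U}(n)$. For $h>0$ the action is
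\begin{equation}\label{action}
A_\Lambda=\tfrac12\sum\nolimits'\Tr S_iS_j+\tfrac12h\sum_{j\in\Lambda}\Tr sS_j ,
\end{equation}
the first sum being over nearest-neighbor pairs. We write $\Prob$ and $\langle\cdot\rangle$ for probability and expectation in the normalized measure proportional to $\ee^{-\beta A_\Lambda}\prod_jd\mu(S_j)$, with $d\mu$ invariant. For $n=1$ the theorem of \cite{SZ} says that $\langle(\Tr sS_0)^2\rangle$ is bounded if $d\ge3$, $\beta\ge3/2$ and $h|\Lambda|\ge1$. We prove the following.

\begin{thm}\label{main}
Let $n\ge1$, $d\ge3$ and $\beta>0$. There are constants $c,C>0$, depending only on $n,d,\beta$, such that for $h|\Lambda|\ge1$ and $u\ge2$
\begin{equation}\label{upper}
\Prob\{\Tr sS_0\ge\ee^u\}\le C\exp\big(-c\,u^3/\log^2u\big).
\end{equation}
In particular every moment $\langle(\Tr sS_0)^k\rangle$, $k>0$, is bounded uniformly in $\Lambda$ and $h\ge|\Lambda|^{-1}$. If in addition $h\le\ee^{-u}$, then
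\begin{equation}\label{lower}
\Prob\{\Tr sS_0\ge c\,\ee^u\}\ge\exp(-Cu^d).
\end{equation}
\end{thm}

\begin{rem}
For $n=1$ the condition $\beta\ge3/2$ is already known to be unnecessary. As Brydges observed, the matrix-tree theorem makes the effective action of \cite{SZ} convex for all $\beta>0$; see \cite{DSZ,Sp,BH}. The Brascamp--Lieb inequality then gives a Gaussian tail for the horospherical field, so \eqref{upper} is stronger even in rank one. For $n\ge2$ we know of no earlier uniform moment bound at any temperature. Niedermaier and Seiler \cite{NS} treat general non-compact targets, but their results concern ground states of transfer operators. The condition $d\ge3$ cannot be dropped; see \cite{BHS} for real hyperbolic spaces and Corollary \ref{green} for general $n$.

Tails of order $\exp(-u^d)$ are known for certain real-valued gradient fields with convex potentials. There the lower bound is due to Deuschel and Giacomin \cite{DG} and the upper bound to Magazinov and Peled \cite{MP}.
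\end{rem}

The moment bounds hold more generally. The matrices $M_j=S_js=T_jT_j^*$ are positive, and $\Tr S_iS_j=\Tr M_iM_j^{-1}$. Add a vertex $*$ with $M_*=1$, and put $\beta_{ij}=\beta$ on lattice edges and $\beta_{j*}=\beta h$. The Gibbs measure is then proportional to
\begin{equation}\label{network}
\exp\Big(-\tfrac14\sum_{\{i,j\}}\beta_{ij}\Tr\big(M_iM_j^{-1}+M_jM_i^{-1}\big)\Big)\prod_{j\in\Lambda}d\mu(M_j).
\end{equation}
This formula makes sense for other weighted graphs and other groups.

\begin{thm}\label{general}
Let $G\subset\mathrm{SL}(N,\mathbb{R})$ be a connected Lie group which is stable under transposition. Assume that its Lie algebra is simple and contains a symmetric matrix $D$ with exactly two distinct eigenvalues. Consider \eqref{network} with spins in $\{TT^{\mathsf T}:T\in G\}$, in either of two settings:
\begin{enumerate}
\item[(a)] on the torus with the weights above, for fixed $d\ge3$ and $\beta>0$, with $h|\Lambda|\ge1$;
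\item[(b)] on finite subsets $\Lambda\ni0$ of a fixed connected, locally finite graph which is transient for the conductances $\beta_{ij}$, with $M_j=1$ outside $\Lambda$.
\end{enumerate}
Then for every $k>0$ the moment $\langle(\Tr M_0)^k\rangle$ is bounded uniformly in $\Lambda$, and in case {\rm(a)} also in $h$.
\end{thm}

Our starting point is that of \cite{SZ}: in horospherical coordinates $Z=X+\ii Y$ the field $X$ is Gaussian once $Y$ is given. In higher rank $Y$ is itself a positive matrix, and we know of no convexity that would control it. We therefore follow a single matrix element $z_j=(Z_j)_{11}$. It lies in $\mathrm{H}^2$, and the law of the field $z$ is invariant under rotations about $\ii$. Let $p(\rho)$ be the density of $z_0$ at distance $\rho$ from $\ii$. Gaussian integration and rotation invariance give two lower bounds on the decay rate $\kappa=-p'/p$. The first, applied with a pinned spin, shows that spins at nearby sites are close together. The second says that $\kappa$ dominates the Dirichlet energy of a function on the lattice, which is near $1$ where the spins are close to $z_0$. Hence $\kappa$ is at least of the order of the capacity of a large cube, and this capacity is large when $d\ge3$.

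The strategy of combining identities from a symmetry with resistance estimates is taken from Disertori, Spencer and Zirnbauer \cite{DSZ}, whose identities come from supersymmetry. Thomson's principle and the construction of flows from random paths are standard \cite[Ch.~2]{LP}.

Sect.~\ref{s:origin} recalls where the targets come from. Sects.~\ref{s:coords} and \ref{s:gauss} introduce the field $z$ and carry out the Gaussian integration. The two bounds on $\kappa$ occupy Sects.~\ref{s:short} and \ref{s:long}. Theorem \ref{main} is proved in Sect.~\ref{s:proof} and Theorem \ref{general} in Sect.~\ref{s:other}.

Several questions remain. We expect \eqref{lower} to give the true order of the tail for every $d\ge3$. We do not treat $\mathrm{U}(p,q)$ with $p\ne q$, or supersymmetric targets. Finally, Corollary \ref{green} determines the order of the averaged Green's function as a quadratic form, but not pointwise.

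\section{Origin of the target spaces}\label{s:origin}

Let $\mathcal H$ be a Hermitian Gaussian band matrix with many orbitals per site. By Fyodorov's method \cite{F}, the average of $|\det(\mathcal H-E+\ii\varepsilon)|^{-2n}$ is an integral over one positive $2n\times2n$ matrix per site, and the integrand becomes $\mathrm{U}(n,n)$-invariant at $\varepsilon=0$; see \cite[Sect.~2]{SZ}. Freezing the massive modes at their saddle point leads to \eqref{action}, with $h$ proportional to $\varepsilon$. This last step is an approximation, and it serves only as motivation.

The other symmetry classes \cite{Z} lead to the other families of classical non-compact symmetric spaces. Each of the ten families contains a series to which Theorem \ref{general} applies:
\begin{gather*}
\mathrm{SU}(n,n),\quad \mathrm{SO}_0(n,n),\quad \mathrm{Sp}(n,n),\quad \mathrm{Sp}(2n,\mathbb{R}),\quad \mathrm{Sp}(2n,\mathbb{C}),\\
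\mathrm{SO}(2n,\mathbb{C}),\quad \mathrm{SO}^*(4n),\quad \mathrm{SL}(n,\mathbb{R}),\quad \mathrm{SL}(n,\mathbb{C}),\quad \mathrm{SL}(n,\mathbb{H}).
\end{gather*}
Here the defining representations are viewed as real ones, and we omit the few small $n$ for which the Lie algebra is not simple. In the first seven cases take $D=\pm1$ on two complementary isotropic subspaces which are orthogonal for the Euclidean structure. In the last three take a traceless real diagonal matrix with two distinct entries.

\section{Horospherical coordinates}\label{s:coords}

In Sects.~\ref{s:coords}--\ref{s:proof} the group is $\mathrm{U}(n,n)$. Unless the torus is mentioned, we work on any finite connected graph with weights $\beta_{ij}>0$. One vertex $b$, the \emph{root}, carries the spin $M_b=1$, and the other spins are integrated with the weight \eqref{network}. Integration along a spanning tree shows that each $\Tr M_j$ has finite moments of all orders. The measure is invariant under the simultaneous conjugation $M_j\mapsto kM_jk^*$ by $k\in K$.

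\emph{The law of $\Tr M_iM_j^{-1}$ does not depend on the root.} Indeed, write $M_j=T_jT_j^*$ with $T_b=1$, and integrate the other $T_j$ over Haar measure. The substitution $T_j\mapsto T_{b'}^{-1}T_j$ moves the root to $b'$ and fixes every $T_j^{-1}T_i$. It preserves the product of Haar measures because the group is unimodular.

Make a unitary change of basis which turns $s$ into $\left(\begin{smallmatrix}0&\ii\\-\ii&0\end{smallmatrix}\right)$. Block Gaussian elimination and the relation $sMs=M^{-1}$ show that each spin has a unique representation
\[
M=TT^*,\qquad T=\begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}Y^{1/2}&0\\0&Y^{-1/2}\end{pmatrix},
\]
with $n\times n$ Hermitian matrices $X$ and $Y>0$. For $n=1$ the coordinates of \cite{SZ} are $X$ and $-\log Y$. The invariant measure is $(\det Y)^{-2n}dX\,dY$. Writing $\|\cdot\|_2$ for the Hilbert--Schmidt norm, we have
\begin{equation}\label{edge}
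\begin{split}
\Tr M_iM_j^{-1}=\|T_j^{-1}T_i\|_2^2&=\Tr Y_iY_j^{-1}+\Tr Y_jY_i^{-1}\\
&\quad+\|Y_j^{-1/2}(X_i-X_j)Y_i^{-1/2}\|_2^2 .
\end{split}
\end{equation}

Set $x_j=(X_j)_{11}$, $y_j=(Y_j)_{11}$ and $z_j=x_j+\ii y_j$. We regard $z_j$ as a point of the upper half-plane $\mathrm{H}^2$, whose distance is given by
\[
2\cosh\dist(z,z')=\frac{y}{y'}+\frac{y'}{y}+\frac{(x-x')^2}{yy'} .
\]
The corresponding point of the unit disk is $w_j=(z_j-\ii)/(z_j+\ii)$.

\begin{lem}\label{project}
For any two vertices $i,j$,
\begin{gather}
\frac{(x_i-x_j)^2}{y_iy_j}\le\|Y_j^{-1/2}(X_i-X_j)Y_i^{-1/2}\|_2^2,\label{key}\\
2\cosh\dist(z_i,z_j)\le\Tr M_iM_j^{-1}.\label{lip}
\end{gather}
The law of the field $(w_j)$ is invariant under $w_j\mapsto\ee^{\ii\varphi}w_j$.
\end{lem}

\begin{proof}
Let $v$ be the first basis vector of $\mathbb{C}^n$. The vector $Y_j^{1/2}v$ has squared length $y_j$, and $x_i-x_j$ is the matrix element of $Y_j^{-1/2}(X_i-X_j)Y_i^{-1/2}$ between $Y_j^{1/2}v$ and $Y_i^{1/2}v$. This gives \eqref{key}. Similarly $y_i\le y_j\Tr Y_iY_j^{-1}$, so \eqref{lip} follows from \eqref{edge}.

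With $Z=X+\ii Y$, multiplication shows that the columns of $\binom{Z}{1}$ span the $+1$ eigenspace of $S=Ms$. Let $k$ act as $\left(\begin{smallmatrix}\cos\psi&\sin\psi\\-\sin\psi&\cos\psi\end{smallmatrix}\right)$ on the coordinates $1$ and $n+1$, and trivially on the others. It is unitary and commutes with $s$, so $k\in K$. The vector $k\binom{Zv}{v}$ lies in the $+1$ eigenspace of $kSk^{-1}$. Its first entry is $z\cos\psi+\sin\psi$, and its lower half is $(\cos\psi-z\sin\psi)v$. Thus $k$ acts by
\[
z\mapsto\frac{z\cos\psi+\sin\psi}{\cos\psi-z\sin\psi},
\]
that is, by $w\mapsto\ee^{2\ii\psi}w$.
\end{proof}

Passing from $M$ to $z$ loses information. The next lemma shows that for tail estimates the loss is only an exponential factor.

\begin{lem}\label{convert}
Let $a$ be a vertex and $\rho=\dist(z_a,\ii)$. With $C$ depending only on $n$,
\[
\Prob\{\Tr M_a\ge\ee^u\}\le C\big\langle\ee^{2n^2\rho}\,\mathbf 1\{\rho\ge u-C\}\big\rangle .
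\]
\end{lem}

\begin{proof}
Fix a spin $M$ and let $\lambda=\|M\|=\|M^{-1}\|$ be its operator norm. By the Cartan decomposition, $M$ is $K$-conjugate to a diagonal matrix $M'=\diag(Y,Y^{-1})$ with $Y_{11}=\lambda$. Its projection to $\mathrm{H}^2$ is $\ii\lambda$. If $k\in K$ and $\|k-1\|\le1/\lambda$, then $\|M'^{-1/2}kM'^{1/2}\|\le2$, and hence $\Tr kM'k^*M'^{-1}\le8n$. By \eqref{lip}, the projection of $kM'k^*$ is at distance at least $\log(\lambda/8n)$ from $\ii$.

Since $\dim K=2n^2$, these $k$ have Haar measure at least $c\lambda^{-2n^2}$. So the average of $\ee^{2n^2\rho}\mathbf 1\{\rho\ge\log(\lambda/8n)\}$ over the $K$-orbit of $M$ is at least a positive constant. Now use $\Tr M\le2n\lambda$ and the $K$-invariance of the law of $M_a$.
\end{proof}

\section{Integration of the $X$ fields}\label{s:gauss}

Condition on the whole field $Y=(Y_j)$. By \eqref{edge} the field $X$, with $X_b=0$, is a centered Gaussian with density proportional to $\ee^{-Q(X)/2}$, where $Q$ is a positive quadratic form. For an edge $e=\{i,j\}$ put $y_e=(y_iy_j/\beta_{ij})^{1/2}$. Then \eqref{key} gives
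\begin{equation}\label{Q}
Q(X)\ge\sum_{e=\{i,j\}}(x_i-x_j)^2/y_e^2 .
\end{equation}

A \emph{flow} is an antisymmetric function $\theta_{ij}$ on oriented edges. Its divergence is $f_i=\sum_j\theta_{ij}$ and its energy is $\mathcal E(\theta)=\sum_e\theta_e^2/\beta_e$. We have $(f,x)=\sum_{\{i,j\}}\theta_{ij}(x_i-x_j)$, and the conditional variance of $(f,x)$ equals $\sup_X(f,x)^2/Q(X)$. The Schwarz inequality therefore yields Thomson's bound
\begin{equation}\label{thomson}
\big\langle(f,x)^2\,\big|\,Y\big\rangle\le\sum_e\theta_e^2y_e^2 ,
\end{equation}
in which $\theta$ may depend on $Y$.

Fix a vertex $a\ne b$, and set $\rho=\dist(z_a,\ii)$ and $\sigma^2=\langle x_a^2\,|\,Y\rangle$. By Lemma \ref{project}, the density of $z_a$ with respect to hyperbolic area is a function $p(\rho)$. The variable $\rho$ itself has density $2\pi p(\rho)\sinh\rho$.

\begin{lem}\label{density}
The function $p$ can be chosen smooth, positive and decreasing on $(0,\infty)$, and $p(1)\le1$. With $\kappa=-p'/p$ we have, almost surely,
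\begin{equation}\label{identity}
\big\langle\sigma^{-2}\,\big|\,z_a\big\rangle=\frac{\kappa(\rho)}{y_a\sinh\rho}.
\end{equation}
\end{lem}

\begin{proof}
Since $x_a$ is conditionally Gaussian, there is a positive function $g$ such that for almost every $(x,y)$
\[
p(\rho)=g(y)\big\langle\sigma^{-1}\ee^{-x^2/2\sigma^2}\,\big|\,y_a=y\big\rangle,
\qquad\cosh\rho=\frac{1+x^2+y^2}{2y}.
\]
For fixed $y$ the conditional expectation is a smooth, positive, decreasing function of $x^2>0$. So $p$ has a version with these properties on $\rho>|\log y|$, and we may let $y\to1$. The logarithmic derivative with respect to $x^2$ gives \eqref{identity}. Finally, $2\pi p(1)(\cosh1-1)\le\Prob\{\rho\le1\}$, so $p(1)\le1$.
\end{proof}

\begin{lem}\label{odd}
Let $F(X,Y)$ be integrable and odd in $X$, and suppose that
$|F(X,Y)-F(X',Y)|^2\le\lambda(Y)\,Q(X-X')$ for all $X,X'$. Then almost surely
\[
\langle F\,|\,z_a\rangle^2\le2\kappa(\rho)\,\langle\lambda\,|\,z_a\rangle .
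\]
\end{lem}

\begin{proof}
Given $Y$, Gaussian regression gives $X=x_aV+X'$. Here $X'$ is a centered Gaussian independent of $x_a$, and $V=V(Y)$ satisfies $Q(V)=\sigma^{-2}$. As $F$ is odd, $F(X',Y)$ has conditional mean zero. Hence $|\langle F\,|\,Y,x_a\rangle|\le\lambda^{1/2}|x_a|/\sigma$. Average this given $z_a$, and apply the Schwarz inequality and \eqref{identity}. It remains to note that $x_a^2\le2y_a(\cosh\rho-1)\le2y_a\sinh\rho$.
\end{proof}

We write $\langle\cdot\rangle_\rho$ for the conditional expectation given $\rho$. Rotate the whole field about $\ii$ so that $\arg w_a$ becomes $\varphi\in[-\pi,\pi]$, and call the result $z_j(\varphi)=x_j(\varphi)+\ii y_j(\varphi)$. Explicitly,
\begin{equation}\label{rotated}
z_j(\varphi)=\ii\,\frac{1+\ee^{\ii\varphi}\tilde w_j}{1-\ee^{\ii\varphi}\tilde w_j},\qquad\tilde w_j=w_j\,\overline{w}_a/|w_a| .
\end{equation}
By rotation invariance, $\arg w_a$ is uniform and independent of $(\tilde w_j)$. So for a function $F$ of the field $z$,
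\begin{equation}\label{cond}
\langle F\,|\,z_a\rangle=\big\langle F(z(\varphi))\big\rangle_\rho\quad\text{evaluated at }\varphi=\arg w_a .
\end{equation}
Each $y_j(\varphi)$ is a Poisson kernel, with mean $1$ over $\varphi$. In particular $\langle y_j\rangle_\rho=1$. At the vertex $a$ we have $1/y_a(\varphi)=\ee^{-\rho}+2\sinh\rho\,\sin^2(\varphi/2)$, and therefore
\begin{equation}\label{poisson}
\frac1{3\varphi^2}\le y_a(\varphi)\sinh\rho\le\frac{\pi^2}{2\varphi^2}
\qquad(\rho\ge1,\ \ \ee^{-\rho}\le|\varphi|\le\pi).
\end{equation}

\section{Bounds at short distances}\label{s:short}

Thomson's bound is quadratic in $y$, whereas symmetry controls only the first moment of $y$. We get around this by steering the flow away from the edges where $y$ is large.

\begin{lem}\label{short}
Let $\gamma$ be a random self-avoiding path between two distinct vertices $a$ and $b$, independent of the spins, and let $\pi_e$ be the probability that it uses the edge $e$. Let $\ell\ge\max\{1,\sum_e\pi_e^{3/2}\beta_e^{-1/2}\}$. Then for any choice of root
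\[
\Prob\{\Tr M_aM_b^{-1}\ge\ee^u\}\le C\exp(-cu^3/\ell^2)\qquad(u\ge C\ell),
\]
where $c,C$ depend only on $n$.
\end{lem}

\begin{proof}
We may take $b$ as the root. Fix $Y$ and put $U=\sum_e\pi_e^{3/2}y_e$. This is the mean over $\gamma$ of $\sum_{e\in\gamma}\pi_e^{1/2}y_e$, so the latter sum is at most $2U$ with probability at least $\frac12$. Average the unit flow along $\gamma$ conditionally on this event. The result is a unit flow $\theta$ from $a$ to $b$ with $|\theta_e|\le2\pi_e$, carried by edges with $\pi_e^{1/2}y_e\le2U$. By \eqref{thomson},
\[
\sigma^2\le\sum_e\theta_e^2y_e^2\le 8U\sum_e\pi_e^{3/2}y_e=8U^2 .
\]
Since $\langle y_e\rangle_\rho\le\beta_e^{-1/2}$, it follows that $\langle\sigma\rangle_\rho\le\sqrt8\,\ell$.

On the other hand, Jensen's inequality and \eqref{identity} give $\langle\sigma\,|\,z_a\rangle\ge(y_a\sinh\rho/\kappa)^{1/2}$. We average this over $\varphi$, using \eqref{poisson} and $\int_{\ee^{-\rho}}^1d\varphi/\varphi=\rho$, and find $\langle\sigma\rangle_\rho\ge c\rho\,\kappa^{-1/2}$. Thus for $\rho\ge1$
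\[
\kappa(\rho)\ge c\rho^2/\ell^2,\qquad p(\rho)\le C\exp(-c\rho^3/\ell^2).
\]
Now apply Lemma \ref{convert}. For $\rho\ge C\ell$ the factor $\ee^{2n^2\rho}\sinh\rho$ is absorbed by reducing $c$.
\end{proof}

\begin{lem}\label{near}
On the torus with $d\ge3$, let $j$ be at distance at most $r$ from $0$, where $r\ge2$. Then for all $h>0$ and $u\ge C\log r$
\[
\Prob\{\dist(z_j,z_0)\ge u\}\le C\exp(-cu^3/\log^2r),
\]
where $c,C$ depend only on $n,d,\beta$.
\end{lem}

\begin{proof}
Assume $j\ne0$. Lift $j$ to a point of $\mathbb{Z}^d$ of least sup-norm $|j|\le r$, and choose $v$ uniformly among the lattice points with $|v|\le|j|$. Go from $0$ to $v$ and then to $j$ along lattice paths which stay within distance $C$ of the two straight segments.

The first path can use a given edge at distance $k\ge1$ from $0$ only if $k\le C|j|$ and $v$ lies in a cone of opening $C/k$. This has probability at most $Ck^{1-d}$. The same holds for the second path, with distances measured from $j$. Project to the torus, which identifies boundedly many of these edges at a time, and erase loops. Then
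\[
\sum_e\pi_e^{3/2}\le C\sum_{1\le k\le Cr}k^{d-1}k^{-3(d-1)/2}\le C\log r .
\]
The claim follows from Lemma \ref{short} and \eqref{lip}.
\end{proof}

For $d=3$ the last sum diverges as $r\to\infty$, so this argument cannot reach the thermodynamic limit. A related borderline, the exponent $2/(d-1)$, occurs in the work of Bella and Sch\"affner \cite{BS} on degenerate random conductances.

\section{Bounds at long distances}\label{s:long}

At long distances we replace the increment $x_i-x_j$ by an angle, whose fluctuations do not depend on the size of $y$. Take $a=0$, put $\delta=\ee^{-\rho/2}$, and define
\[
\omega_j=\frac1{2\pi}\int_{-\delta}^{\delta}y_j(\varphi)\,d\varphi\in[0,1],\qquad H_j=\langle\omega_j\rangle_\rho .
\]
Thus $\omega_j$ is the harmonic measure, seen from $w_j$, of the arc of length $2\delta$ centered at $w_0/|w_0|$.

\begin{lem}\label{energy}
Let $\theta$ be a non-random flow with divergence $f$. For almost every $\rho$,
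\[
|(f,H)|^2\le\kappa(\rho)\,\mathcal E(\theta).
\]
\end{lem}

\begin{proof}
Let
\[
\Theta(z,z')=2\arctan\frac{x-x'}{y+y'}=\pi-2\arg(z-\bar z'),\qquad F=\sum_{\{i,j\}}\theta_{ij}\,\Theta(z_i,z_j).
\]
(Geometrically, $\Theta$ is the signed area of the triangle with vertices $z,z',\infty$.) The function $F$ is bounded and odd in $X$, and $|\partial_x\Theta|\le2/(y+y')\le(yy')^{-1/2}$. By \eqref{Q} and the Schwarz inequality, Lemma \ref{odd} applies with $\lambda=\mathcal E(\theta)$. In view of \eqref{cond} it gives, for almost every $\rho$,
\begin{equation}\label{Fbound}
\big\langle F(z(\varphi))\big\rangle_\rho^2\le2\kappa(\rho)\,\mathcal E(\theta).
\end{equation}
This holds for almost every $\varphi$, and hence for every $\varphi$ by continuity.

From \eqref{rotated} we have $dz_j/d\varphi=(1+z_j^2)/2$, so that $\frac{d}{d\varphi}\log(z_i-\bar z_j)=(z_i+\bar z_j)/2$. Taking imaginary parts, $\frac{d}{d\varphi}\Theta(z_i,z_j)=y_j-y_i$. Therefore $\frac{d}{d\varphi}F(z(\varphi))=-(f,y(\varphi))$, and
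\[
2\pi(f,\omega)=F(z(-\delta))-F(z(\delta)).
\]
Take $\langle\cdot\rangle_\rho$ and use \eqref{Fbound}.
\end{proof}

When $h|\Lambda|=1$, no unit flow into the vertex $*$ has small energy. The constant mode of $H$ therefore needs an estimate of its own.

\begin{lem}\label{zero}
On the torus with root $*$ and $h|\Lambda|\ge1$, for almost every $\rho$,
\[
|\Lambda|^{-1}\sum_{j\in\Lambda}H_j\le\ee^{-\rho/4}\big(1+2\kappa(\rho)/\beta\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Define real functions $\xi,\eta$ by $\xi(\varphi)+\ii\eta(\varphi)=|\Lambda|^{-1}\sum_j\langle z_j(\varphi)\rangle_\rho$. By \eqref{lip} we have $|z_j(\varphi)|\le\ee^{\dist(z_j,\ii)}\le\Tr M_j$, which has finite conditional mean for almost every $\rho$. So by \eqref{rotated}, $\xi+\ii\eta$ is the continuous boundary value of a holomorphic function on the disk which equals $\ii$ at the center. Let $\oint$ denote the mean over $\varphi$. The mean value property for this function and its square gives
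\[
\oint\eta=1,\qquad\oint\eta^2=1+\oint\xi^2 .
\]
Keeping only the edges $\{j,*\}$ in \eqref{Q}, we find
\[
\Big(|\Lambda|^{-1}\sum_jx_j\Big)^2\le\frac{Q(X)}{\beta h|\Lambda|}\;|\Lambda|^{-1}\sum_jy_j .
\]
Lemma \ref{odd}, applied to $F=|\Lambda|^{-1}\sum_jx_j$, now gives $\xi^2\le2\kappa\eta/\beta$. Hence $\oint\eta^2\le1+2\kappa/\beta$. The quantity to be bounded is $\frac1{2\pi}\int_{-\delta}^\delta\eta\,d\varphi$, which is at most $(\delta\oint\eta^2)^{1/2}$.
\end{proof}

\section{Bounds on the spin}\label{s:proof}

The next lemma joins the estimates of the two preceding sections.

\begin{lem}\label{join}
Let $f$ be a real function on the vertices with $\sum_jf_j=1$, and let $\ee^{u/4}\ge16\sum_j|f_j|$. Suppose that $\kappa(\rho)\ge\kappa_0\ge0$ for almost every $\rho\in[u,2u]$ at which $(f,H)\ge\frac14$. Then
\[
p(2u)\le\ee^{-\kappa_0u/2}+\sum_j|f_j|\Prob\{\dist(z_j,z_0)\ge u/4\}.
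\]
\end{lem}

\begin{proof}
Note that $u\ge1$, and let $\rho\in[u,2u]$. By \eqref{poisson},
\[
1-\omega_0\le\frac{\pi}{2\delta\sinh\rho}\le4\ee^{-u/2}.
\]
The function $\log y$ is $1$-Lipschitz on $\mathrm{H}^2$. So $\dist(z_j,z_0)<u/4$ implies $y_j(\varphi)\le\ee^{u/4}y_0(\varphi)$ for all $\varphi$, and hence $1-\omega_j\le4\ee^{-u/4}$. Set
\[
q(\rho)=\sum_j|f_j|\Prob\{\dist(z_j,z_0)\ge u/4\mid\rho\}.
\]
We obtain $(f,H)\ge1-\sum_j|f_j|(1-H_j)\ge\frac34-q(\rho)$. Thus $\kappa\ge\kappa_0$ almost everywhere on the part of $[u,2u]$ where $q\le\frac12$.

If that part has length at least $u/2$, then $p(2u)\le p(u)\ee^{-\kappa_0u/2}\le\ee^{-\kappa_0u/2}$. Otherwise $q>\frac12$ on a subset of length at least $u/2$. Since $p$ decreases, we then have
\[
\langle q(\rho)\rangle\ge\tfrac u2\cdot\tfrac12\cdot2\pi\,p(2u)\sinh u\ge p(2u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
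Let $u$ be large, in terms of $n,d,\beta$ only. Let $B\subset\Lambda$ be a cube of side $r=\min\{L,\lceil u^3\rceil\}$ containing $0$, and put $f=\mathbf 1_B/|B|$ and $f'=f-|\Lambda|^{-1}$ on $\Lambda$. There is a flow on the lattice edges with divergence $f'$ and energy $\beta^{-1}(f',(-\Delta)^{-1}f')$, where $\Delta$ is the lattice Laplacian.

This energy vanishes if $r=L$. Otherwise it is at most $Cr^{2-d}\le Cu^{-3}$, as one sees in Fourier space by using $|\hat f|\le1$ for the nonzero momenta below $1/r$ and Parseval's identity for the others. Lemmas \ref{energy} and \ref{zero} give, for almost every $\rho\ge u$,
\[
(f,H)\le C(\kappa u^{-3})^{1/2}+\ee^{-u/4}(1+2\kappa/\beta)^{1/2}.
\]
For large $u$ the right side is less than $\frac14$ whenever $\kappa\le u^2$. So Lemma \ref{join} applies with $\kappa_0=u^2$. Together with Lemma \ref{near} it yields
\[
p(2u)\le\ee^{-u^3/2}+C\exp(-cu^3/\log^2u).
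\]
Since $\Tr sS_0=\Tr M_0$, Lemma \ref{convert} turns this into \eqref{upper} for large $u$. The remaining $u$ are covered by increasing $C$. The moment bounds follow by integration.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
As for scalar fields \cite{DG}, we estimate the cost of raising a peak. We may assume that $u$ is an integer. Let $|j|$ be the sup-distance from $0$ on the torus, and let $B=\{j:|j|\le u\}$. By the moment bounds, for a suitable $C$ the event
\[
\Omega=\Big\{\Tr M_0\le C,\ \ \sum_{j\in B}(\Tr M_j)^2\le Cu^d\Big\}
\]
has probability at least $\frac12$. Put $\tau_j=\max\{u-|j|,0\}$ and $g_j=\diag(\ee^{\tau_j/2}1_n,\ee^{-\tau_j/2}1_n)$. In the basis of Sect.~\ref{s:coords} these matrices belong to the group, so the map $M_j\mapsto g_jM_jg_j$ preserves $\prod d\mu(M_j)$.

The map changes only those terms of the action whose sites lie in $B$. A changed edge term is at most $\ee\,\Tr M_i\Tr M_j$. A changed field term is at most $h\ee^u\Tr M_j\le\Tr M_j$. So on $\Omega$ the action increases by at most $Cu^d$, and the image of $\Omega$ has probability at least $\frac12\ee^{-C\beta u^d}$. On this image $\Tr M_0\ge c\,\ee^u$, because $\|M_0^{-1}\|\le C$ on $\Omega$. Theorem \ref{main} is proved.
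\end{proof}

For $n=1$ the covariance $\langle x_ix_j\rangle$ is, up to normalization, the averaged Green's function (1.14) of \cite{SZ}. For every $n$, the bound on the second moment makes it comparable to the free Green's function.

\begin{cor}\label{green}
Let $\mathcal G=\beta^{-1}(-\Delta+h)^{-1}$ and $\chi=\langle(\Tr sS_0)^2\rangle$. In any dimension, for all real $f$ on $\Lambda$,
\[
\chi^{-1}(f,\mathcal Gf)\le\langle(f,x)^2\rangle\le\chi\,(f,\mathcal Gf).
\]
Moreover $\chi^2\ge\mathcal G(0,0)$. Thus for $h=|\Lambda|^{-1}$ the moment $\chi$ stays bounded as $L\to\infty$ if and only if $d\ge3$.
\end{cor}

\begin{proof}
Both $y_j$ and $(Y_j^{-1})_{11}$ are at most $\Tr M_j$, and $\chi\ge1$. For the upper bound, average \eqref{thomson} for the flow of least energy whose divergence on $\Lambda$ is $f$. That energy is $(f,\mathcal Gf)$.

For the lower bound use $\langle(f,x)^2|Y\rangle=\sup_X\,[2(f,x)-Q(X)]$. Insert a non-random $X$ in which only the entries $x_j$ are nonzero. Then
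\[
Q(X)=\sum_{\{i,j\}}\beta_{ij}(x_i-x_j)^2(Y_i^{-1})_{11}(Y_j^{-1})_{11}
\]
has mean at most $\chi\,(x,\mathcal G^{-1}x)$, and we optimize over $x$. Finally, \eqref{lip} gives $x_0^2\le y_0\Tr M_0\le(\Tr M_0)^2$, whence $\chi^{-1}\mathcal G(0,0)\le\chi$.
\end{proof}

\section{Other graphs and other targets}\label{s:other}

\subsection{Transient graphs}\label{s:transient}

We first prove case (b) of Theorem \ref{general} for $\mathrm{U}(n,n)$. Identify all vertices outside $\Lambda$ to form the root $*$, adding the weights of parallel edges.

A network is transient exactly when it carries a unit flow of finite energy from $0$ to infinity \cite[Ch.~2]{LP}. Given $\varepsilon>0$, set such a flow to zero on finitely many edges, so that the remainder has energy at most $\varepsilon$. The divergence $f$ of the remainder has finite support and total mass $1$, and it does not depend on $\Lambda$. After the identification the divergence is $f-\mathbf 1_{\{*\}}$, with the mass of $f$ outside $\Lambda$ placed at $*$. Since $H_*=\delta/\pi$, Lemma \ref{energy} gives
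\[
(f,H)\le\ee^{-\rho/2}+(\varepsilon\kappa)^{1/2}.
\]
So for large $u$ Lemma \ref{join} applies with $\kappa_0=1/(64\varepsilon)$.

For each $j\ne0$ in the support of $f$ fix a path from $j$ to $0$, and apply Lemma \ref{short} to its loop-erased image. With \eqref{lip} we obtain
\[
p(2u)\le\ee^{-u/(128\varepsilon)}+C_\varepsilon\exp(-c_\varepsilon u^3)\qquad(u\ge u_\varepsilon),
\]
with constants independent of $\Lambda$. As $\varepsilon$ is arbitrary, Lemma \ref{convert} bounds every moment.

\subsection{Projection to a real hyperbolic space}

Now let $G$ be as in Theorem \ref{general}, with Lie algebra $\mathfrak g$ and maximal compact subgroup $K=G\cap\mathrm{SO}(N)$. We use the standard theory of restricted roots \cite[Chs.~VI, VII]{K}, and constants may depend on $G$. The group is unimodular, so the root of the graph can be moved as before.

Scale $D$ so that its eigenvalues differ by $1$. Then $\operatorname{ad}D$ gives a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, and the product of any two matrices in $\mathfrak g_1$ is zero. Choose a maximal abelian space $\mathfrak a\ni D$ of symmetric matrices in $\mathfrak g$, and a system of positive roots which are non-negative on $D$. The root system is irreducible, so the highest root involves every simple root, and it takes the value $1$ on $D$. Hence exactly one simple root $\alpha$ has $\alpha(D)=1$. Every root occurring in $\mathfrak g_1$ is $\alpha$ plus a sum of other simple roots, and $2\alpha$ is not a root.

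Let $m$ be the dimension of the root space $\mathfrak g^\alpha$. The spaces $\mathfrak g^{\pm\alpha}$ generate a group $G_\alpha$ with Lie algebra $\mathfrak{so}(m+1,1)$ and symmetric space $\mathrm{H}^{m+1}$. By the Iwasawa decomposition each spin has a unique representation
\[
M=TT^{\mathsf T},\qquad T=(1+X)\,\nu\,\ee^{t}.
\]
Here $X\in\mathfrak g_1$, $t\in\mathfrak a$, and $\nu$ lies in the group generated by the positive root spaces in $\mathfrak g_0$. The pair $Y=(\nu,t)$ takes over the role of the matrix $Y$. Let $x$ be the component of $X$ in $\mathfrak g^\alpha$, and put $y=\ee^{\alpha(t)}$. With a suitable Euclidean norm on $\mathfrak g^\alpha$, the pair $z=(x,y)$ is a point of the upper half-space $\mathrm{H}^{m+1}$. We check that the results of Sect.~\ref{s:coords} and the bound \eqref{Q} carry over.

\emph{Rotations and distances.} Let $P$ be the group generated by $\ker\alpha\subset\mathfrak a$ and by the positive root spaces other than $\mathfrak g^\alpha$. It is normal in the solvable group formed by the matrices $T$, and $T\mapsto z$ is the quotient homomorphism. Since $G_\alpha$ normalizes $P$, the map $M\mapsto z$ commutes with the action of $G_\alpha$. So the law of the field $z$ is invariant under the rotations $\mathrm{SO}(m+1)$ about $(0,1)$. A homomorphism is Lipschitz for left-invariant metrics. As $\det M=1$, this gives the substitute
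\[
\dist(z_i,z_j)\le C\log\Tr M_iM_j^{-1}
\]
for \eqref{lip}.

\emph{The Gaussian field.} We have
\[
T_j^{-1}T_i=\ee^{-t_j}\nu_j^{-1}\nu_i\ee^{t_i}+\ee^{-t_j}\nu_j^{-1}(X_i-X_j)\nu_i\ee^{t_i}.
\]
With respect to the eigenspaces of $D$ the first term is block diagonal and the second is off-diagonal, so they are orthogonal. The invariant measure is unchanged by translations of $X$. Hence $X$ is a centered Gaussian given $Y$.

Decompose the $N\times N$ matrices into weight spaces of $\operatorname{ad}\mathfrak a$. These are mutually orthogonal and are preserved by left and right multiplication by $\ee^t$. The component of weight $\alpha$ in $\nu_j^{-1}(X_i-X_j)\nu_i$ is $v=x_i-x_j$, since all other terms have higher weight. By the Schwarz inequality,
\[
\tfrac12\|\ee^{-t_j}v\ee^{t_i}\|_2^2+\tfrac12\|\ee^{-t_i}v\ee^{t_j}\|_2^2
\ge\Tr\big(v^{\mathsf T}\ee^{-t_i-t_j}v\,\ee^{t_i+t_j}\big)=\frac{\|v\|_2^2}{y_iy_j}.
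\]
Thus \eqref{Q} holds up to a constant factor.

\emph{From $z$ back to $M$.} The Weyl orbit of $\alpha$ is symmetric under change of sign and spans $\mathfrak a^*$. So every $M$ is $K$-conjugate to some $M'=\ee^{2t}$ with $\alpha(t)\ge c\log\|M\|$. If $\|k-1\|\le\|M\|^{-N}$, then $\Tr kM'k^{\mathsf T}M'^{-1}\le4N$. The proof of Lemma \ref{convert} therefore gives
\begin{equation}\label{convert2}
\Prob\{\Tr M_a\ge\ee^u\}\le C\big\langle\ee^{C\rho}\,\mathbf 1\{\rho\ge cu-C\}\big\rangle ,
\end{equation}
where $\rho$ is now the distance from $z_a$ to $(0,1)$.

\subsection{Proof of Theorem \ref{general}}

Suppose first that $m=1$. The proof of \eqref{upper} and the argument of Sect.~\ref{s:transient} used only the properties just checked. They apply with changed constants and give both (a) and (b).

Suppose now that $m\ge2$. Let $\theta$ be the unit flow of least energy from $0$ to $*$. Its energy $R$ is bounded. In case (a) it equals $\beta^{-1}(-\Delta+h)^{-1}(0,0)$, and in case (b) it is at most the resistance from $0$ to infinity. By \eqref{thomson}, the conditional covariance matrix $\Sigma$ of $x_0\in\mathbb{R}^m$ is at most $\bar\sigma^2$ times the identity, where $\bar\sigma^2=C\sum_e\theta_e^2y_e^2$.

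The density of $z_0$ has the form
\[
p(\rho)=g(y)\big\langle(\det\Sigma)^{-1/2}\ee^{-(x,\Sigma^{-1}x)/2}\,\big|\,y_0=y\big\rangle .
\]
Along almost every ray in $x$ this is a convergent Laplace transform in $|x|^2$. As in Lemma \ref{density}, $p$ is therefore smooth and decreasing with $p(1)\le C$, and differentiation along the ray gives
\[
\langle\bar\sigma^{-2}\,|\,z_0\rangle\le|x_0|^{-2}\big\langle(x_0,\Sigma^{-1}x_0)\,\big|\,z_0\big\rangle=\frac{\kappa(\rho)}{y_0\sinh\rho}.
\]
The bound \eqref{poisson} still holds, with $\varphi$ the polar angle on the sphere $S^m$. So by Jensen's inequality, for $\rho\ge1$,
\[
\langle\bar\sigma^m\rangle_\rho\ge\kappa^{-m/2}\big\langle(y_0\sinh\rho)^{m/2}\big\rangle_\rho
\ge c\,\kappa^{-m/2}\int_{\ee^{-\rho}}^1\varphi^{-m}\varphi^{m-1}d\varphi=c\rho\,\kappa^{-m/2}.
\]
On $\mathrm{H}^{m+1}$ the function $y^m$ is harmonic, so rotation invariance gives $\langle y_j^m\rangle_\rho=1$. Since $m/2\ge1$, the Minkowski and Schwarz inequalities yield $\langle\bar\sigma^m\rangle_\rho\le(CR)^{m/2}$. Hence $\kappa(\rho)\ge c\rho^{2/m}/R$, and $p(\rho)\le C\exp(-c\rho^{1+2/m})$ for $\rho\ge1$. By \eqref{convert2} all moments are bounded. \qed

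\end{document}
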